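\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PPAD}{\textsf{PPAD}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\MK}{\mathcal{K}}

\title{Anonymous Games: Smoothness and Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an anonymous game, a player's payoff depends on its own action and on how many opponents
take each action. When the number of actions $k$ is constant, Nash equilibria of these games admit
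a polynomial-time approximation scheme. Two questions have remained open: whether there is a
\emph{fully} polynomial-time approximation scheme (FPTAS), and whether the known \PPAD-hardness of
high-accuracy equilibria, which requires seven actions, holds with two.

We show that finding a $2^{-n^c}$-approximate Nash equilibrium of an $n$-player anonymous game with
\emph{two} actions is \PPAD-complete for every constant $c>0$. We also show that there is \emph{no FPTAS}
for any sufficiently large constant $k$, assuming that some problem in \PPAD\ requires time
$2^{L^{\Omega(1)}}$ on inputs of length $L$. Under the same assumption, the dependence on the
accuracy $\ep$ must be $\exp(\log^{\Omega(k)}(1/\ep))$, which matches the best known algorithm up to the
coefficient of $k$.

Both reductions are stated in terms of the smooth strategies of Daskalakis, Golowich, Haghtalab and Shetty. If each player's
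strategy has bounded density with respect to a base measure of its own, then this measure identifies the
player inside the anonymous counts. We construct anonymous games whose equilibria are forced to have this property.
\end{abstract}

\section{Introduction}

In many interactions among a large number of agents, such as congestion, voting, or the adoption of a
technology, each agent cares about how many others take each action and is indifferent to who they are.
\emph{Anonymous games} model such interactions while allowing every player its own preferences
\cite{Mil96,Blo99}. An anonymous game with $n$ players and $k$ actions is described by $O(kn^k)$ numbers,
which is polynomial in $n$ when $k$ is a constant. We assume throughout that $k$ is constant.

Computing approximate Nash equilibria is \PPAD-hard in general \cite{DGP09,CDT09,Rub18}, and anonymous games are
one of the main exceptions. Daskalakis and Papadimitriou gave a polynomial-time approximation scheme for them
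\cite{DP15}. After further improvements \cite{DDKT16,DKS16}, an $\ep$-approximate equilibrium can be found in time
$\poly(n)\cdot \exp(O(\log^k(1/\ep)))$ \cite{DKS16}. Polynomial time suffices for $\ep=n^{-1+c}$, for any constant
$c>0$ \cite{CDS17}. In the other direction, Chen, Durfee and Orfanou \cite{CDO15} proved \PPAD-completeness for
$k\ge 7$ and $\ep=2^{-n^c}$.

These works leave two basic questions, which to our knowledge have stayed open (see \cite{DP15,CDO15,CDS17}).
\emph{Is there an FPTAS}, that is, an algorithm whose running time is polynomial in the input length and in $1/\ep$?
\emph{Is the problem hard when there are only two actions?} A hardness proof for either question faces the same obstacle.
It needs each player to react to particular opponents, whose identities the game hides. The reduction of \cite{CDO15}
recovers identities by putting each simulated player at its own scale, with the help of several additional actions.
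As a result, $\log(1/\ep)$ is at least the size of the simulated instance, so the reduction says nothing about an FPTAS.

\paragraph{Smooth strategies as names.}
Daskalakis, Golowich, Haghtalab and Shetty \cite{DGHS23} call a mixed strategy \emph{$\sigma$-smooth} if its density with
respect to a base measure is at most $1/\sigma$. They show that confining players to smooth strategies makes
normal-form games easier to solve. We observe that in anonymous games the same restriction can have the opposite effect.
Give each player a different base measure. A player who is held close to its base measure leaves a recognizable
trace in the distribution of the counts, so that the others can read its strategy by polynomial interpolation.
With $r$ actions devoted to this purpose, base measures can be placed on an $r$-dimensional grid, and polynomials of
degree about $M^{1/r}$ tell $M$ players apart. It then remains to \emph{enforce} smoothness in an ordinary anonymous
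game, where players may use any strategy.

\paragraph{Our contributions.}
We prove the following results, which are compared with earlier work in Table~\ref{tab:results}.
\begin{itemize}
\item For every constant $c>0$, finding a $2^{-n^c}$-approximate Nash equilibrium of an $n$-player anonymous game
with \textbf{two actions} is \PPAD-complete (Theorem~\ref{thm:two}).
\item Any $M$-player binary polymatrix game reduces to a $k$-action anonymous game with
$\log(1/\ep)=O(M^{1/r}\log M)$, where $r=\lfloor (k-3)/2\rfloor$ (Theorem~\ref{thm:reduction}).
Thus, if \PPAD\ is subexponentially hard (Hypothesis~\ref{hyp}), there is \textbf{no FPTAS} for any sufficiently large
constant $k$, and the dependence on $\ep$ must be $\exp(\log^{\Omega(k)}(1/\ep))$ (Corollary~\ref{cor:fptas}).
\item Under the same hypothesis and for the same $k$, accuracy $n^{-1-c}$ cannot be reached in polynomial time
(Corollary~\ref{cor:threshold}). Together with \cite{CDS17}, this places the limit of polynomial-time approximation at $1/n$.
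\end{itemize}
A quantitative hypothesis is needed in the last two items. Because of the algorithm of \cite{DKS16},
\PPAD-hardness at inverse polynomial accuracy would put all of \PPAD\ in quasipolynomial time.
We do not determine whether an FPTAS exists for small values of $k$, such as $k=2$.

\begin{table}[htbp]
\centering
\begin{tabular}{|c|c|c|}
\hline
Accuracy & Earlier work & This paper\\ \hline
$\ep=2^{-n^c}$ & \PPAD-complete for $k\ge7$ \cite{CDO15} & \PPAD-complete for $k\ge2$\\ \hline
General $\ep$ & time $\poly(n)\exp(O(\log^k\frac1\ep))$ \cite{DKS16} &
factor $\exp(\log^{\Omega(k)}\frac1\ep)$ is needed$^\dagger$\\ \hline
$\ep=n^{-1\pm c}$ & polynomial time for $n^{-1+c}$ \cite{CDS17} & not polynomial for $n^{-1-c}$\,$^\dagger$\\ \hline
\end{tabular}
\caption{Computing $\ep$-approximate Nash equilibria of anonymous games with $n$ players and $k$ actions.
{\small $\dagger$: Under Hypothesis~\ref{hyp}, for every sufficiently large constant $k$.}}
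\label{tab:results}
\end{table}

\subsection{Connections to Earlier Work}

\paragraph{Smooth Nash equilibria.}
We take from \cite{DGHS23} the notions of smooth strategy and strong smooth equilibrium, including the remark that
the base measure may be arbitrary. Our reductions also resemble their lower bounds. There, a dominant matching pennies
layer in the style of \cite{CDT09} forces every equilibrium to be close to the base measure, a small perturbation carries the
hard instance, and padding adjusts the parameters. Their algorithms rest on a sampling lemma, which we do not use.
Anonymous games are not considered in \cite{DGHS23}.

\paragraph{Hardness with seven actions.}
The closest earlier result is that of \cite{CDO15}. Their ``radix game'' forces the players to use prescribed
probabilities, using auxiliary players who fix an aggregate of the others' strategies. They then split one action in
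two and encode a polymatrix game in the split. We use both ideas in Section~\ref{sec:fptas}. What is new there is the
replacement of separate scales by a multidimensional grid. Section~\ref{sec:two} needs different gadgets, since with two
actions there is no room for a split or for actions reserved for auxiliary players.

\paragraph{Moments and product payoffs.}
The algorithms of \cite{DP15,DDKT16,DKS16} enumerate a cover of the possible distributions of the counts, indexed by
low-order moments. Lower bounds on the size of such covers \cite{DKS16} show that these moments carry a great deal of
information, and our grid is close to them in spirit. Those bounds restrict only algorithms that enumerate a cover.
Payoffs that are products of affine functions of the opponents' strategies, which we use in Section~\ref{sec:two},
appear in the games with many equilibria of McKelvey and McLennan \cite{MM97}.

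\paragraph{The hardness assumption.}
Hypothesis~\ref{hyp} asks only for \emph{some} positive exponent. It is much weaker than the Exponential Time
Hypothesis for \PPAD\ used in \cite{Rub16,DGHS23}, and it follows from the subexponential hardness of
learning with errors \cite{JKKZ21}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes definitions. Section~\ref{sec:smooth} shows how smooth strategies identify players.
Section~\ref{sec:fptas} rules out an FPTAS, Section~\ref{sec:two} treats two actions, and
Section~\ref{sec:discussion} lists open problems. Complete proofs are in the appendices.

\section{Preliminaries}
\label{sec:prelim}

Let $\Delta^k$ be the set of distributions on $[k]$, and let $\MH^k_n$ be the set of \emph{histograms}, that is,
vectors of $k$ nonnegative integers with sum $n$. Asymptotic notation hides dependence on $k$.

\begin{definition}[Anonymous games]
An anonymous game with $n$ players and $k$ actions is given by tables of rational numbers
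$u_{i,a}:\MH^k_{n-1}\to[0,1]$, for $i\in[n]$ and $a\in[k]$. For a profile $x\in(\Delta^k)^n$ we write
$u_{i,a}(x)=\E\,u_{i,a}(N)$, where $N$ is the histogram of the actions of the players $j\ne i$, drawn independently
from the $x_j$. The \emph{regret} of action $a$ for player $i$ is $\max_b u_{i,b}(x)-u_{i,a}(x)$.
The profile is an \emph{$\ep$-approximate Nash equilibrium} if each player's expected regret is at most $\ep$. It is an
\emph{$\ep$-well-supported Nash equilibrium} ($\ep$-WSNE) if every action played with positive probability has regret at most $\ep$.
\end{definition}

Expected payoffs can be computed in polynomial time by dynamic programming. If $\phi$ takes values in an interval of
length $R$, then for any two profiles $x,x'$,
\begin{equation}
\label{eq:tv}
|\E_x\,\phi(N)-\E_{x'}\,\phi(N)|\le R\sum_j \TV(x_j,x'_j).
\end{equation}

It is convenient to allow \emph{$B$-bounded games}, in which payoffs lie in $[-B,B]$ and each player is restricted to
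a nonempty \emph{menu} of actions. Strategies and regrets then refer only to the menus. The next two lemmas are standard
\cite{DGP09,CDO15,CDS17}.

\begin{lemma}[Normalization]
\label{lem:normalize}
Given a $B$-bounded game $G$ with $B\ge1$, and $\eta\in(0,1)$, we can construct in polynomial time an anonymous game with
the same players and actions, each of whose $\frac{\eta^2}{512nB^2}$-approximate Nash equilibria yields an $\eta$-WSNE of $G$ in polynomial time.
\end{lemma}

\begin{lemma}[Padding]
\label{lem:pad}
Given an $n$-player anonymous game $G$ and $n'\ge n$, we can construct in time polynomial in $n'$ and the size of $G$ an $n'$-player
anonymous game $G'$ with the same actions and the following property. For $\ep<1$, every $\ep$-approximate Nash equilibrium of $G'$
restricts to a $3n'\ep$-approximate Nash equilibrium of $G$, and every $\ep$-WSNE of $G'$ restricts to an $\ep$-WSNE of $G$.
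\end{lemma}

\paragraph{Polymatrix games.}
A \emph{binary polymatrix game} with $M\ge2$ players is a pair $(A,b)$ with $A\in\mathbb{Q}^{M\times M}$, $b\in\mathbb{Q}^M$,
$A_{ii}=0$, and $|b_i|+\sum_j|A_{ij}|\le1$ for all $i$. At a profile $y\in[0,1]^M$, player $i$ prefers action $1$ to action $0$ by
\[
f_i(y)=b_i+\sum_{j\ne i}A_{ij}y_j .
\]
Let $\reg(f,t)=\max\{f,0\}-tf$. For $t\in[0,1]$ this is $1$-Lipschitz and positively homogeneous in $f$. The profile $y$ is a
\emph{$\delta$-approximate equilibrium} if $\reg(f_i(y),y_i)\le\delta$ for all $i$. Rubinstein proved the following for games of
degree three, whose payoffs can be scaled by a constant to meet our normalization.

\begin{theorem}[\cite{Rub18}]
\label{thm:polymatrix}
There is a constant $\delta_0\in(0,1)$ such that finding a $\delta_0$-approximate equilibrium of a binary polymatrix game is \PPAD-hard.
\end{theorem}

\begin{hypothesis}[Subexponential hardness of \PPAD]
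\label{hyp}
There is a constant $\alpha>0$ such that no algorithm finds $\delta_0$-approximate equilibria of $M$-player binary polymatrix
games in time $2^{O(M^\alpha)}$ times a polynomial in the input length.
\end{hypothesis}

By Theorem~\ref{thm:polymatrix}, the hypothesis holds as soon as some problem in \PPAD\ requires time $2^{L^{\beta}}$ on
inputs of length $L$, for some $\beta>0$. Our reductions are deterministic, so the randomized version of the hypothesis gives
the same conclusions for randomized algorithms.

\section{Smooth Strategies in Anonymous Games}
\label{sec:smooth}

We begin with the definitions of \cite{DGHS23}, allowing each player its own base measure.

\begin{definition}[Smooth strategies and equilibria]
Let $\mu\in\Delta^k$ and $\sigma\in(0,1]$. The \emph{$\sigma$-smooth} strategies with respect to $\mu$ form the polytope
$\MK_\sigma(\mu)=\{x\in\Delta^k: x_a\le\mu_a/\sigma \text{ for all } a\}$. Given base measures $\mu_1,\dots,\mu_n$, a profile $x$ is
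$\sigma$-smooth if $x_i\in\MK_\sigma(\mu_i)$ for all $i$. It is a \emph{strong $\ep$-approximate $\sigma$-smooth equilibrium} if, in addition,
no player $i$ gains more than $\ep$ by moving to another strategy in $\MK_\sigma(\mu_i)$.
\end{definition}

\subsection{Base measures on a grid}
\label{sec:grid}

Fix a constant $r\ge1$. Consider $M$ players with the $r+2$ actions $[r]\cup\{+,-\}$. Let $g=\lceil M^{1/r}\rceil$, assign to
each player $i$ a distinct tuple $(i_1,\dots,i_r)\in[g]^r$, and set
\[
c_{i,a}=\frac{i_a}{2rg}\quad(a\in[r]),\qquad c_{i,0}=1-\sum_{a\in[r]}c_{i,a}\ \ge\ \frac12 .
\]
The base measure $\mu_i$ gives mass $c_{i,a}/3$ to each $a\in[r]$ and splits the remaining mass equally between $+$ and $-$.
Each of these two actions gets more than $1/3$. Hence $x_i$ is $1/3$-smooth if and only if $x_{i,a}\le c_{i,a}$ for all $a\in[r]$.
The profiles that meet all these caps with equality are the profiles $\hat x(y)$, for $y\in[0,1]^M$, given by
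\[
\hat x_{i,a}=c_{i,a}\quad(a\in[r]),\qquad \hat x_{i,+}=c_{i,0}\,y_i,\qquad \hat x_{i,-}=c_{i,0}(1-y_i).
\]
At such a profile, every player can estimate every other player's $y_j$ from the histogram without bias.

\begin{lemma}[Identification on a grid]
\label{lem:grid}
Let $\Lambda=2M(6rM^2)^{rg}$, so that $\log\Lambda=O(M^{1/r}\log M)$. For all $i\ne j$ we can compute in polynomial time a function
$\phi_{ij}:\MH^{r+2}_{M-1}\to[-\Lambda,\Lambda]$ with the following property. For every $y\in[0,1]^M$, if $N$ is the histogram of the
opponents of $i$ under $\hat x(y)$, then $\E\,\phi_{ij}(N)=y_j$.
\end{lemma}

The proof shows that the sums $\sum_j \hat x_{j,+}\,L(c_j)$ have unbiased estimators for all polynomials $L$, and then takes $L$ to
be a Lagrange polynomial of the grid. The size of the estimator is exponential only in the degree, which is at most $rg$.

Call an anonymous game with these players and actions \emph{capped} if each action in $[r]$ always pays $1$, and $+$ and $-$
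always pay at most $1/2$. In a capped game the players want to fill their caps. Lemma~\ref{lem:grid} then lets their choices
between $+$ and $-$ simulate a polymatrix game.

\begin{theorem}[Hardness of smooth equilibria]
\label{thm:smooth}
Given an $M$-player binary polymatrix game and $\delta\in(0,1)$, we can construct in polynomial time a capped game,
each of whose strong $\frac{\delta}{12\Lambda M}$-approximate $1/3$-smooth equilibria yields a $\delta$-approximate equilibrium
of the polymatrix game in polynomial time.
\end{theorem}

\subsection{Base measures on a line}
\label{sec:line}

With two actions, we identify a strategy with the probability $x_p\in[0,1]$ of action $1$, a base measure with a \emph{base point}
$\xi_p\in[0,1]$, and a histogram with the number $N$ of opponents who play $1$. Define
\[
\chi_t(N)=(t-1)^N\,t^{\,n-1-N},\qquad \chi'_t(N)=\frac{\partial}{\partial t}\chi_t(N).
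\]
Each opponent $q$ contributes to $\chi_t(N)$ an independent factor with mean $t-x_q$. So, from the point of view of player $p$,
\begin{equation}
\label{eq:chi}
\E\,\chi_t(N)=\prod_{q\ne p}(t-x_q),\qquad \E\,\chi'_t(N)=\frac{d}{dt}\prod_{q\ne p}(t-x_q).
\end{equation}
For $t\in[0,1]$ we have $|\chi_t|\le1$ and $|\chi'_t|\le n$. Evaluating at a base point isolates the displacement of one player.

\begin{lemma}[Identification on a line]
\label{lem:line}
Let $x$ be $\sigma$-smooth with respect to base points $(\xi_q)$, and let $\kappa=1/\sigma-1$. Let $i\ne j$, and suppose that
$|\xi_j-\xi_q|\ge s$ for all $q\ne j$, where $s>0$ and $n\kappa\le s$. Put $\omega_{ij}=\prod_{q\ne i,j}(\xi_j-\xi_q)$.
Then, from the point of view of player $i$,
\[
\E\bigl[-\chi_{\xi_j}(N)/\omega_{ij}\bigr]=(x_j-\xi_j)(1+\theta)\qquad\text{for some } |\theta|\le 2n\kappa/s .
\]
\end{lemma}

\section{Ruling Out a Fully Polynomial Scheme}
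\label{sec:fptas}

To apply Theorem~\ref{thm:smooth} to ordinary equilibria, we must make the players respect their caps. The key observation is that a
player who knows the total probability that \emph{all} players put on an action can infer its own probability from that of its
opponents. Its payoff can therefore push this probability toward any chosen value. We add one \emph{referee} for each $a\in[r]$,
who keeps the total at the intended value by taxing or subsidizing action $a$.

\begin{lemma}[Enforcing the caps]
\label{lem:referee}
Given a capped game $G$ and $\ep\in(0,1)$, we can construct in polynomial time a $2M$-bounded game with $M+r$ players and $2r+3$ actions,
each of whose $\frac{\ep^3}{32r^2M^2}$-WSNE yields a strong $\ep$-approximate $1/3$-smooth equilibrium of $G$ in polynomial time.
\end{lemma}

The loss in accuracy is only polynomial. Combining this lemma with Theorem~\ref{thm:smooth} gives our first main result.

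\begin{theorem}[Reduction with few bits of accuracy]
\label{thm:reduction}
Fix $k\ge5$ and let $r=\lfloor(k-3)/2\rfloor$. Given an $M$-player binary polymatrix game and $\delta\in(0,1)$, we can construct in polynomial time
an anonymous game with $M+r$ players and $k$ actions, and a number $\ep>0$ with
\[
\log(1/\ep)=O\bigl(M^{1/r}\log M+\log(1/\delta)\bigr),
\]
such that each $\ep$-approximate Nash equilibrium of the anonymous game yields a $\delta$-approximate equilibrium of the polymatrix game in polynomial time.
\end{theorem}

\begin{corollary}[No FPTAS]
\label{cor:fptas}
Assume Hypothesis~\ref{hyp} with exponent $\alpha$. Let $k\ge5$, $r=\lfloor(k-3)/2\rfloor$ and $0<a<\alpha r$. Then no algorithm finds
$\ep$-approximate Nash equilibria of $k$-action anonymous games in time $\exp(O(\log^a(1/\ep)))$ times a polynomial in the input length.
In particular, there is no FPTAS if $r>1/\alpha$.
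\end{corollary}

Cheng, Diakonikolas and Stewart \cite{CDS17} observed that accuracy $n^{-1-c}$ in polynomial time would give an FPTAS.
We thus obtain the following.

\begin{corollary}
\label{cor:threshold}
Assume Hypothesis~\ref{hyp}, and let $\lfloor(k-3)/2\rfloor>1/\alpha$ and $c>0$. In $n$-player $k$-action anonymous games, neither an
$n^{-1-c}$-approximate Nash equilibrium nor an $n^{-c}$-WSNE can be found in polynomial time.
\end{corollary}

\section{Hardness with Two Actions}
\label{sec:two}

\begin{theorem}[\PPAD-completeness for two actions]
\label{thm:two}
For every constant $c>0$ and every $k\ge2$, finding a $2^{-n^c}$-approximate Nash equilibrium of an $n$-player $k$-action anonymous game is \PPAD-complete.
\end{theorem}

We specify a two-action game by \emph{advantage functions} $v_p:\{0,\dots,n-1\}\to\mathbb{Q}$. Action $1$ pays $v_p(N)$ and action $0$ pays $0$.
Then $x$ is an $\ep$-WSNE exactly when, for all $p$,
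\begin{equation}
\label{eq:wsne}
x_p>0\ \Rightarrow\ \E\,v_p\ge-\ep,\qquad\qquad x_p<1\ \Rightarrow\ \E\,v_p\le\ep .
\end{equation}
The referees of Section~\ref{sec:fptas} had actions of their own, so their moves could not be confused with anybody else's.
Now any player can imitate any other. We therefore need a gadget that can be analyzed with no assumption on the rest of the game.

\subsection{A pair of players that confines itself}

A \emph{$(c,\gamma)$-pair}, for $c\in(0,1/4)$ and $\gamma>0$, consists of two players $Q,R$ with advantages
\[
v_Q=\chi_c-2\gamma,\qquad v_R=-\chi_c-\gamma .
\]
Let $W=\prod_{q\notin\{Q,R\}}(c-x_q)$. By \eqref{eq:chi}, $\E\,v_Q=W(c-x_R)-2\gamma$ and $\E\,v_R=W(x_Q-c)-\gamma$.
So the two players play matching pennies with stakes $W$, and pay a small fee for action $1$. The other players affect
only the stakes, and changing the sign of $W$ only reverses who is trying to match whom.

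\begin{lemma}[Pairs]
\label{lem:pair}
Let $\ep\le\gamma/4$. In every $\ep$-WSNE of a game containing a $(c,\gamma)$-pair, the following hold.
\begin{enumerate}
\item[(a)] $x_Q\le4c$ and $x_R\le4c$.
\item[(b)] If $|W|c<3\gamma/4$, then $x_Q=x_R=0$.
\item[(c)] If $|W|c\ge5\gamma$, then $x_Q$ and $x_R$ are within $\frac{9\gamma}{4|W|}<\frac c2$ of $c$, and $|W(2c-x_Q-x_R)-\gamma|\le2\ep$.
\end{enumerate}
\end{lemma}

We also use \emph{reversed} pairs, obtained by exchanging the two actions. Write $w_q=1-x_q$ and $\bar\chi_t(N)=\chi_t(n-1-N)$, and let
$\bar\chi'_t$ be the derivative of $\bar\chi_t$ in $t$. A reversed $(c,\gamma)$-pair has advantages $v_Q=-\bar\chi_c+2\gamma$ and $v_R=\bar\chi_c+\gamma$.
Equation~\eqref{eq:chi} holds for $\bar\chi$, and Lemma~\ref{lem:pair} holds for reversed pairs, with $w$ in place of $x$ throughout.

\subsection{A game whose equilibria are all smooth}
\label{sec:construction}

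Our game has one \emph{main player} for each player of the polymatrix game, and two kinds of pairs.

\emph{Mirror pairs} let a main player observe its own strategy. By Lemma~\ref{lem:pair}(c), a reversed pair at location $d$ is displaced by
$\gamma/W$, where $W$ is a product over all other players. The statistic $\bar\chi'_d$ shows main player $i$ this displacement multiplied
by the same product without $i$'s own factor. What remains is $\gamma/(d-w_i)$. By partial fractions, $D$ mirror pairs can then supply a restoring force
proportional to $-(x_i-\xi_i)^D$. For large odd $D$ this force is negligible inside a small interval around $\xi_i$ and dominant outside it,
so it acts as a smoothness constraint.

A mirror pair fails if another player sits at its location. \emph{Alarm pairs} prevent this. They normally play $0$. If a main player moves toward
the mirror pairs, it raises the stakes of all alarm pairs. This makes a count possible that otherwise has probability zero,
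and that count carries a large penalty.

\paragraph{Parameters.}
Let $(A,b)$ be an $M$-player binary polymatrix game, let $\delta\in(0,1)$, and let $D$ be the least odd integer with $D\ge\max\{3,2/\delta\}$.
There are $n=3M+2D$ players. For $\ell\in[M]$ and $h\in[D]$, set
\[
c_\ell=8^{-n-\ell},\quad d_h=8^{-h-1},\quad s=c_M/M,\quad \lambda=s^{n+1},\quad \rho=\lambda^5,\quad \gamma=\lambda^4\rho^D .
\]
Note that $s\le8^{-n}\le d_D/2$, and that $\log(1/\gamma)=O(Dn^2)$.

\paragraph{Players.}
\begin{itemize}
\item For $\ell\in[M]$, alarm pair $\ell$ is a $(c_\ell,\gamma_\ell)$-pair with $\gamma_\ell=2c_\ell^{3M-1}$. Both its players have base point $0$.
\item For $h\in[D]$, mirror pair $h$ is a reversed $(d_h,\gamma)$-pair. Both its players have base point $1-d_h$.
\item For $i\in[M]$, main player $i$ has base point $\xi_i=is$ and advantage
\[
v_i=C_i+\rho^DS_i-\gamma^{-2}\cdot\mathbf{1}[N\ge2D+M].
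\]
\end{itemize}
Here the restoring term $C_i$ and the signal term $S_i$ are
\[
C_i=1+\frac1\gamma\sum_{h=1}^D\beta_{ih}\,\bar\chi'_{d_h},\qquad
S_i=b_i+\sum_{j\in[M]\setminus\{i\}}\frac{A_{ij}}2\Bigl(1-\frac{\chi_{\xi_j}}{\rho\,\omega_{ij}}\Bigr),
\]
where $\beta_{ih}=(1-\xi_i-d_h)^D/\prod_{h'\ne h}(d_h-d_{h'})$, and $\omega_{ij}$ is as in Lemma~\ref{lem:line}, the product running
over all players other than $i$ and $j$. Finally, let $\Pi(w)=\prod_{h=1}^D(w-d_h)$.

\begin{lemma}[Every equilibrium is smooth]
\label{lem:valid}
Every $\gamma^2$-WSNE $x$ of this game is $\sigma$-smooth with respect to the base points, for $\sigma=1/(1+\lambda^2)$.
Moreover, each main player $i$ has $x_i\le2c_M$, and $z_i=(x_i-\xi_i)/\rho$ satisfies
\begin{equation}
\label{eq:balance}
\Bigl|\frac{z_i^D}{\Pi(1-x_i)}-\E\,S_i\Bigr|\le\lambda .
\end{equation}
\end{lemma}

Given smoothness, Lemma~\ref{lem:line} shows that $\E\,S_i\approx f_i(y)$ for $y_j=(1+z_j)/2$. Then \eqref{eq:balance} says that $z_i$ is, up to a
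constant factor, the $D$-th root of $f_i(y)$. For large $D$ this is an approximate best response, which proves Theorem~\ref{thm:two}.
The details are in Appendix~\ref{app:two}.

\section{Discussion and Open Problems}
\label{sec:discussion}

Individual base measures give names to the players of an anonymous game, and the game itself can force the players to keep these names.
Several questions remain.
\begin{itemize}
\item \textbf{An FPTAS for few actions.} The number of actions in Corollary~\ref{cor:fptas} depends on the exponent $\alpha$, and
Theorem~\ref{thm:two} uses exponentially small $\ep$. Is there an FPTAS for two actions?
\item \textbf{The coefficient of $k$.} With $k$ actions we encode roughly $\log^{k/2}(1/\ep)$ players, whereas the exponent in the
algorithm of \cite{DKS16} is $\log^k(1/\ep)$. We have not tried to optimize this coefficient.
\item \textbf{Structured payoffs.} Our payoffs oscillate as functions of the counts. Does hardness persist in natural subclasses, for
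instance when each advantage function is monotone, with the direction depending on the player?
\end{itemize}

\begin{thebibliography}{DGHS23}
\small
\bibitem[Blo99]{Blo99} M.~Blonski. Anonymous games with binary actions. \emph{Games and Economic Behavior}, 28(2), 1999.
\bibitem[CDO15]{CDO15} X.~Chen, D.~Durfee, and A.~Orfanou. On the complexity of Nash equilibria in anonymous games. In \emph{STOC}, 2015.
\bibitem[CDS17]{CDS17} Y.~Cheng, I.~Diakonikolas, and A.~Stewart. Playing anonymous games using simple strategies. In \emph{SODA}, 2017.
\bibitem[CDT09]{CDT09} X.~Chen, X.~Deng, and S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. \emph{Journal of the ACM}, 56(3), 2009.
\bibitem[DDKT16]{DDKT16} C.~Daskalakis, A.~De, G.~Kamath, and C.~Tzamos. A size-free CLT for Poisson multinomials and its applications. In \emph{STOC}, 2016.
\bibitem[DGHS23]{DGHS23} C.~Daskalakis, N.~Golowich, N.~Haghtalab, and A.~Shetty. Smooth Nash equilibria: Algorithms and complexity. arXiv preprint, September 2023.
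\bibitem[DGP09]{DGP09} C.~Daskalakis, P.~W. Goldberg, and C.~H. Papadimitriou. The complexity of computing a Nash equilibrium. \emph{SIAM Journal on Computing}, 39(1), 2009.
\bibitem[DKS16]{DKS16} I.~Diakonikolas, D.~M. Kane, and A.~Stewart. The Fourier transform of Poisson multinomial distributions and its algorithmic applications. In \emph{STOC}, 2016.
\bibitem[DP15]{DP15} C.~Daskalakis and C.~H. Papadimitriou. Approximate Nash equilibria in anonymous games. \emph{Journal of Economic Theory}, 156, 2015.
\bibitem[JKKZ21]{JKKZ21} R.~Jawale, Y.~T. Kalai, D.~Khurana, and R.~Zhang. SNARGs for bounded depth computations and PPAD hardness from sub-exponential LWE. In \emph{STOC}, 2021.
\bibitem[Mil96]{Mil96} I.~Milchtaich. Congestion games with player-specific payoff functions. \emph{Games and Economic Behavior}, 13(1), 1996.
\bibitem[MM97]{MM97} R.~D. McKelvey and A.~McLennan. The maximal number of regular totally mixed Nash equilibria. \emph{Journal of Economic Theory}, 72(2), 1997.
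\bibitem[Rub16]{Rub16} A.~Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. In \emph{FOCS}, 2016.
\bibitem[Rub18]{Rub18} A.~Rubinstein. Inapproximability of Nash equilibrium. \emph{SIAM Journal on Computing}, 47(3), 2018.
\end{thebibliography}

\appendix

\section{Proofs from Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:normalize}]
Replace each payoff $u$ of a menu action by $\frac12+\frac u{4B}\in[\frac14,\frac34]$, and let all other actions pay $0$.
Put $\ep=\eta/(8B)<1/4$. An $\ep$-WSNE of the new game uses only menu actions, and it is a $4B\ep$-WSNE of $G$, where $4B\ep\le\eta$.

Given an $\frac{\ep^2}{8n}$-approximate Nash equilibrium of the new game, let each player move the mass of all actions with regret
above $\ep/2$ to a best response. By Markov's inequality each player moves mass at most $\ep/(4n)$. By \eqref{eq:tv}, each expected
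payoff changes by at most $\ep/4$, so the result is an $\ep$-WSNE. Finally, $\ep^2/(8n)=\eta^2/(512nB^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pad}]
Add $n'-n$ players who receive $1$ for the first action and $0$ for all others. An original player subtracts $n'-n$ from the count of the
first action and uses its old payoff, or receives $0$ if the count becomes negative. In an $\ep$-WSNE all new players play the first action.
In an $\ep$-approximate Nash equilibrium they all do so with probability at least $1-n'\ep$. So the expected payoffs of the original players in
$G$ and $G'$ differ by at most $n'\ep$, and their expected regrets in $G$ are at most $\ep+2n'\ep$.
\end{proof}

\section{Proofs from Section~\ref{sec:smooth}}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Fix $i$ and write $c_l=(c_{l,1},\dots,c_{l,r})$. For a histogram $N$, define a formal power series in $t=(t_1,\dots,t_r)$ by
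\[
\Phi_N(t)=N_+\prod_{a\in[r]}(1+t_a)^{N_a}\prod_{l\ne i}\bigl(1+\langle c_l,t\rangle\bigr)^{-1}.
\]
Write $N_+$ as a sum of indicators, one for each player $j\neq i$. By independence,
\[
\E\Bigl[N_+\prod_a(1+t_a)^{N_a}\Bigr]=\sum_{j\ne i}\hat x_{j,+}\prod_{l\ne i,j}\bigl(1+\langle c_l,t\rangle\bigr),
\qquad\text{so}\qquad
\E\,\Phi_N(t)=\sum_{j\ne i}\frac{\hat x_{j,+}}{1+\langle c_j,t\rangle}.
\]
For a multi-index $\nu$, let $m_\nu=|\nu|!/(\nu_1!\cdots\nu_r!)$, and let $\psi_\nu(N)$ be the coefficient of $t^\nu$ in $\Phi_N$
multiplied by $(-1)^{|\nu|}/m_\nu$. Comparing coefficients gives
\begin{equation}
\label{eq:moments}
\E\,\psi_\nu(N)=\sum_{j\ne i}\hat x_{j,+}\,c_j^\nu .
\end{equation}
Let $T=t_1+\dots+t_r$. The coefficients of each factor $1+t_a$ and $(1+\langle c_l,t\rangle)^{-1}$ are bounded in absolute value by those of
$(1-T)^{-1}$, and $\Phi_N$ has at most $2M$ such factors. So the coefficients of $\Phi_N$ are bounded by those of $M(1-T)^{-2M}$, and
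\[
|\psi_\nu(N)|\le M\binom{2M+|\nu|-1}{|\nu|}\le M(2M)^{|\nu|}.
\]
Now consider the Lagrange polynomial
\[
L_j(z)=\prod_{a\in[r]}\ \prod_{e\in[g]\setminus\{j_a\}}\frac{2rg\,z_a-e}{j_a-e}=\sum_\nu L_{j,\nu}z^\nu .
\]
It satisfies $L_j(c_j)=1$, and $L_j(c_l)=0$ for $l\ne j$. Its degree is at most $rg$, and $\sum_\nu|L_{j,\nu}|\le(3rg)^{rg}\le(3rM)^{rg}$.
Set $\phi_{ij}=c_{j,0}^{-1}\sum_\nu L_{j,\nu}\psi_\nu$. By \eqref{eq:moments}, $\E\,\phi_{ij}=\hat x_{j,+}/c_{j,0}=y_j$. Also
$|\phi_{ij}|\le 2M(2M)^{rg}(3rM)^{rg}=\Lambda$. Only the coefficients of total degree at most $rg$ are needed. There are polynomially many of them and they
have polynomial bit length, so $\phi_{ij}$ is computable in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Define a capped game by
\[
u_{i,-}=\frac14,\qquad u_{i,+}=\frac14+\frac1{4\Lambda}\Bigl(b_i+\sum_{j\ne i}A_{ij}\phi_{ij}\Bigr)\in\Bigl[0,\frac12\Bigr].
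\]
By Lemma~\ref{lem:grid}, $u_{i,+}(\hat x(y))-u_{i,-}(\hat x(y))=f_i(y)/(4\Lambda)$ for every $y$.

Let $x$ be a strong $\ep$-approximate $1/3$-smooth equilibrium, with $\ep=\delta/(12\Lambda M)$. Put $m_i=x_{i,+}+x_{i,-}$. Smoothness
gives $m_i\ge c_{i,0}\ge1/2$. Let
\[
y_i=x_{i,+}/m_i,\qquad F_i=u_{i,+}(x)-u_{i,-}(x),\qquad \bar u_i=y_iu_{i,+}(x)+(1-y_i)u_{i,-}(x)\le\tfrac12 .
\]
By filling its caps and putting the remaining mass on the better of $+$ and $-$, player $i$ gains
\[
(m_i-c_{i,0})(1-\bar u_i)+c_{i,0}\,\reg(F_i,y_i)\le\ep .
\]
Both terms are nonnegative, so $m_i-c_{i,0}\le2\ep$ and $\reg(F_i,y_i)\le2\ep$. Since $\TV(x_i,\hat x_i(y))=m_i-c_{i,0}$,
inequality \eqref{eq:tv} gives $|F_i-f_i(y)/(4\Lambda)|\le M\ep$. Therefore
$\reg(f_i(y),y_i)\le4\Lambda(2\ep+M\ep)\le\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
Smoothness means that $x_q\le(1+\kappa)\xi_q$ and $1-x_q\le(1+\kappa)(1-\xi_q)$, so $|x_q-\xi_q|\le\kappa$ for all $q$. By \eqref{eq:chi},
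\[
\E\bigl[-\chi_{\xi_j}/\omega_{ij}\bigr]=(x_j-\xi_j)\prod_{q\ne i,j}\frac{\xi_j-x_q}{\xi_j-\xi_q}.
\]
Each factor of the product is within $\kappa/s$ of $1$. So the product is within $e^{n\kappa/s}-1\le2n\kappa/s$ of $1$.
\end{proof}

\section{Proofs from Section~\ref{sec:fptas}}

\begin{proof}[Proof of Lemma~\ref{lem:referee}]
Let $\tau=(\ep/(4rM))^2$ and $\eta=\ep\tau/2=\ep^3/(32r^2M^2)$. Add the actions $0^*,1^*,\dots,r^*$ and one referee for each $a\in[r]$.
The original players have the menu $[r]\cup\{+,-\}$, and referee $a$ has the menu $\{0^*,a^*\}$.
On histograms that can arise from these menus, the payoffs are as follows. On all other histograms they are $0$.
\begin{itemize}
\item Player $i$ receives $N_a-\sum_{j\ne i}c_{j,a}+M(1-2N_{a^*})$ for action $a\in[r]$.
\item Player $i$ receives $\tau u_{i,\pm}$ for action $\pm$, where $u_{i,\pm}$ is its payoff in $G$, evaluated on the counts of the original actions.
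\item Referee $a$ receives $N_a-\sum_jc_{j,a}$ for $a^*$, and $0$ for $0^*$.
\end{itemize}
This game is $2M$-bounded. Fix an $\eta$-WSNE. Let $x_i$ be the strategy of player $i$, and let $\pi_a$ be the probability that referee $a$ plays $a^*$. Put
\[
e_{i,a}=x_{i,a}-c_{i,a},\qquad E_a=\sum_ie_{i,a}\in[-M,M],\qquad p_a=E_a+M(1-2\pi_a).
\]
The expected payoff of player $i$ for $a\in[r]$ is $p_a-e_{i,a}$. The expected payoff of referee $a$ for $a^*$ is $E_a$.

\paragraph{The caps are nearly met.}
If $E_a>\eta$ then $\pi_a=1$, and if $E_a<-\eta$ then $\pi_a=0$. In both cases $p_aE_a=E_a^2-M|E_a|\le0$.
If $|E_a|\le\eta$, then $p_aE_a\le\eta^2+M\eta\le M\tau$. So $p_aE_a\le M\tau$ always.

Compare $x_i$ with a strategy that puts mass exactly $c_{i,a}$ on each $a\in[r]$. Under either strategy, the actions $+$ and $-$ contribute between $0$ and $\tau/2$
to the expected payoff. Since $x_i$ is within $\eta\le\tau/2$ of optimal, we get $\sum_ae_{i,a}(p_a-e_{i,a})\ge-\tau$. Summing over $i$,
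\[
\sum_{i,a}e_{i,a}^2\le\sum_ap_aE_a+M\tau\le2rM\tau .
\]
By the Cauchy--Schwarz inequality, $\sum_{i,a}|e_{i,a}|\le2rM\sqrt\tau=\ep/2$.

\paragraph{Rounding to a smooth equilibrium.}
It follows that $x_{i,+}+x_{i,-}\ge c_{i,0}-\ep/2>0$. Put $y_i=x_{i,+}/(x_{i,+}+x_{i,-})$ and $\hat x=\hat x(y)$. We have
$\TV(x_i,\hat x_i)\le\sum_a|e_{i,a}|$, so \eqref{eq:tv} gives $|u_{i,\pm}(x)-u_{i,\pm}(\hat x)|\le\ep/4$.
If $y_i>0$, then $u_{i,+}(x)\ge u_{i,-}(x)-\eta/\tau$, and hence $u_{i,+}(\hat x)\ge u_{i,-}(\hat x)-\ep$. The symmetric statement holds if $y_i<1$.
A best smooth response in $G$ fills the caps and puts the remaining mass on the better of $+$ and $-$. So no player gains more than $\ep$ by a smooth
deviation from $\hat x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Apply Theorem~\ref{thm:smooth}, then Lemma~\ref{lem:referee} with accuracy $\delta/(12\Lambda M)$, and then Lemma~\ref{lem:normalize}.
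If $k=2r+4$, first add one action that belongs to no menu. The final accuracy is $(\delta/(\Lambda M))^{O(1)}$, and $\log\Lambda=O(M^{1/r}\log M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fptas}]
By Theorem~\ref{thm:reduction} with $\delta=\delta_0$, such an algorithm would solve $M$-player binary polymatrix games in time
$\exp(O(M^{a/r}\log^aM))$ times a polynomial in the input length. Since $a/r<\alpha$, this contradicts Hypothesis~\ref{hyp}. An FPTAS is the case $a=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Given an $n$-player game and $\ep\in(0,1)$, apply Lemma~\ref{lem:pad} with $n'=\max\{n,\lceil(3/\ep)^{1/c}\rceil\}$.
An $(n')^{-1-c}$-approximate Nash equilibrium or an $(n')^{-c}$-WSNE of the padded game restricts to an $\ep$-approximate Nash equilibrium of the original game.
So a polynomial-time algorithm for either task would give an FPTAS.
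\end{proof}

\section{Proofs from Section~\ref{sec:two}}
\label{app:two}

\subsection{Proof of Lemma~\ref{lem:pair}}

\begin{proof}
By \eqref{eq:wsne} and $\ep\le\gamma/4$,
\begin{align*}
x_Q>0&\ \Rightarrow\ W(c-x_R)\ge3\gamma/4, & x_Q<1&\ \Rightarrow\ W(c-x_R)\le9\gamma/4,\\
x_R>0&\ \Rightarrow\ W(x_Q-c)\ge3\gamma/4, & x_R<1&\ \Rightarrow\ W(x_Q-c)\le9\gamma/4 .
\end{align*}
This set of implications is unchanged if we exchange $Q$ with $R$ and replace $W$ by $-W$. So in drawing conclusions from it we may assume $W\ge0$.

If $x_Q=0$, then $W(x_Q-c)\le0$, so $x_R=0$. If $x_Q>0$, then $x_R<c$ and $Wc\ge3\gamma/4$. In that case $x_R<1$, so
$x_Q-c\le9\gamma/(4W)\le3c$. This proves (a) and (b).

Now suppose $Wc\ge5\gamma$. By (a) we have $x_Q<1$, so $c-x_R\le9\gamma/(4W)<c/2$. Thus $x_R>0$, which gives $x_Q>c$.
As above, $x_R<c$ and $x_Q-c\le9\gamma/(4W)$. This proves the first part of (c), and shows that $x_Q,x_R\in(0,1)$.
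Therefore, for either sign of $W$, \eqref{eq:wsne} gives $|W(c-x_R)-2\gamma|\le\ep$ and $|W(x_Q-c)-\gamma|\le\ep$. Subtracting proves the second part.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:valid}}

\begin{proof}
Let $x$ be an $\ep$-WSNE with $\ep=\gamma^2$. Since $\ep\le\gamma/4$ and $\ep\le\gamma_\ell/4$ for all $\ell$, Lemma~\ref{lem:pair} applies to every pair.
By part (a) of that lemma, the players of alarm pair $\ell$ have $x_q\le4c_\ell$, and those of mirror pair $h$ have $w_q\le4d_h$. In particular,
\begin{equation}
\label{eq:mirrormass}
\sum_{q\text{ mirror}}w_q\le8\sum_hd_h\le\frac17 .
\end{equation}
The base point of a main player is at distance at least $s$ from every other base point, so $|\omega_{ij}|\ge s^n$. Also $|\beta_{ih}|\le s^{-D}$, so
$\sum_h|\beta_{ih}|\le ns^{-n}$. Hence, for every value of $N$,
\begin{equation}
\label{eq:crude}
|\rho^DS_i|\le\rho^{D-1}s^{-n}\le\frac{\rho^{D-1}}{2\lambda}\le1,\qquad
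|C_i|+|\rho^DS_i|\le2+\frac{n^2s^{-n}}\gamma\le\frac{s^{-2n}}\gamma .
\end{equation}

\paragraph{Step 1: every main player has $x_i\le1/2$.}
Suppose that $x_i>1/2$ for some main player $i$. We claim that for each $\ell\in[M]$, some player $q$ has $x_q$ in the interval $J_\ell=(c_\ell/2,\,2c_\ell)$.

Fix $\ell$, write $c=c_\ell$, and suppose that no player outside alarm pair $\ell$ lies in $J_\ell$. We bound the product $W$ of this pair from below.
By \eqref{eq:mirrormass}, the mirror players contribute at least $1-\frac17-2Dc\ge\frac12$ in absolute value. Player $i$ contributes at least $\frac14$.
Each of the remaining $3M-3$ players contributes at least $c/2$. So
\[
|W|c\ge2^{-3M}c^{3M-2}\ge10\,c^{3M-1}=5\gamma_\ell,
\]
where we used $c\le8^{-n}\le2^{-3M}/10$. By Lemma~\ref{lem:pair}(c), both players of the pair lie in $J_\ell$. This proves the claim.

The intervals $J_\ell$ are disjoint and lie below $1/2$. So we have found $M$ distinct players, other than $i$ and the mirror players, each of whom plays $1$
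with probability at least $c_M/2\ge s/2$. By \eqref{eq:mirrormass}, all $2D$ mirror players play $1$ with probability at least $6/7$. Thus player $i$ sees
$N\ge2D+M$ with probability at least $\frac67(s/2)^M\ge s^n$. Using \eqref{eq:crude} and $\gamma\le s^{4n}$,
\[
\E\,v_i\le\frac{s^{-2n}}\gamma-\frac{s^n}{\gamma^2}\le\frac{s^{-2n}-s^{-3n}}\gamma<-\ep .
\]
This contradicts $x_i>0$.

\paragraph{Step 2: the mirror pairs are in place.}
By Step 1, every main or alarm player has $w_q\ge1/2$. Let $W_h=\prod_q(d_h-w_q)$, where $q$ runs over the players outside mirror pair $h$.
We show by induction on $h$ that $|W_h|\ge s^n$ and that Lemma~\ref{lem:pair}(c) applies to pair $h$.
The players of an earlier pair $h'<h$ have $w_q\ge d_{h'}/2\ge4d_h$, by induction. Those of a later pair $h'>h$ have $w_q\le4d_{h'}\le d_h/2$.
So every factor of $W_h$ has absolute value at least $d_h/2\ge s$. Hence $|W_h|\ge s^n$ and $|W_h|d_h\ge\lambda\ge5\gamma$, which completes the induction.
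Writing $Q,R$ for the players of pair $h$, we conclude that
\begin{equation}
\label{eq:mirror}
|w_Q-d_h|,\ |w_R-d_h|\le3\gamma s^{-n}\le\lambda^3,\qquad |W_h(2d_h-w_Q-w_R)-\gamma|\le2\gamma^2 .
\end{equation}

\paragraph{Step 3: the restoring force.}
Fix a main player $i$ and a mirror pair $h$. Let $V(t)=\prod_{q\notin\{i,Q,R\}}(t-w_q)$. Then $V(d_h)=W_h/(d_h-w_i)$ and $|V'(d_h)|\le n$.
By \eqref{eq:chi}, from the point of view of player $i$,
\[
\E\,\bar\chi'_{d_h}=V(d_h)(2d_h-w_Q-w_R)+V'(d_h)(d_h-w_Q)(d_h-w_R).
\]
Since $|d_h-w_i|\ge1/4$, \eqref{eq:mirror} gives
\[
\Bigl|\frac1\gamma\,\E\,\bar\chi'_{d_h}-\frac1{d_h-w_i}\Bigr|\le8\gamma+9n\gamma s^{-2n}\le17n\gamma s^{-2n}.
\]
As $D$ is odd and $x_i-\xi_i=1-\xi_i-w_i$, the partial fraction expansion in the variable $w_i$ reads
\[
-\frac{(x_i-\xi_i)^D}{\Pi(w_i)}=1+\sum_{h=1}^D\frac{\beta_{ih}}{d_h-w_i}.
\]
Combining the last two displays with $\sum_h|\beta_{ih}|\le ns^{-n}$, we obtain
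\begin{equation}
\label{eq:force}
\Bigl|\E\,C_i+\frac{(x_i-\xi_i)^D}{\Pi(w_i)}\Bigr|\le17n^2\gamma s^{-3n}=17n^2s^3\lambda\rho^D\le\frac{\lambda\rho^D}2 .
\end{equation}
Note also that $\ep\le\lambda\rho^D/2$, and that $0<\Pi(w_i)\le1$ because $w_i\ge1/2$.

\paragraph{Step 4: main players are not far above their base points.}
Suppose $x_i>\xi_i$. Then $\E\,v_i\ge-\ep$. The penalty term of $v_i$ is never positive, so \eqref{eq:crude} and \eqref{eq:force} give
\begin{equation}
\label{eq:near}
|x_i-\xi_i|^D\le\frac{\rho^{D-1}}{2\lambda}+\lambda\rho^D\le\frac{\rho^{D-1}}\lambda=\lambda^{5D-6}\le\lambda^{3D},
\end{equation}
where the last step uses $D\ge3$. So every main player has $x_i\le\xi_i+\lambda^3\le2c_M$.

\paragraph{Step 5: the alarm is off.}
We show by induction on $\ell$ that both players of alarm pair $\ell$ have $x_q=0$. Earlier alarm pairs are at $0$, later ones are at most $c_\ell/2$, and main
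players are at most $2c_\ell$. Each of these $3M-2$ players contributes a factor of absolute value at most $c_\ell$ to $W$. Each mirror player contributes at most $1$.
So $|W|c_\ell\le c_\ell^{3M-1}=\gamma_\ell/2$, and Lemma~\ref{lem:pair}(b) completes the induction.

It follows that a main player always sees $N\le2D+M-1$. Its penalty term therefore has expectation zero.

\paragraph{Step 6: conclusion.}
Suppose $x_i<\xi_i$. Then $\E\,v_i\le\ep$. Since the penalty vanishes, \eqref{eq:crude} and \eqref{eq:force} give \eqref{eq:near} in this case too.
Together with \eqref{eq:mirror}, this shows that $|x_q-\xi_q|\le\lambda^3\le\lambda^2\min\{\xi_q,1-\xi_q\}$ for every main or mirror player $q$.
The alarm players are exactly at their base points. Hence $x$ is $\sigma$-smooth for $1/\sigma=1+\lambda^2$.

Finally, every main player has $x_i\in(0,1)$, so $|\E\,C_i+\rho^D\,\E\,S_i|\le\ep$. Substituting \eqref{eq:force} and dividing by $\rho^D$ gives \eqref{eq:balance}.
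\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}

\begin{proof}
Let $x$ be a $\gamma^2$-WSNE of the game of Section~\ref{sec:construction}. For the main players put
\[
z_i=(x_i-\xi_i)/\rho,\qquad y_i=(1+z_i)/2,\qquad Z=\max_i|z_i|,\qquad \Pi_i=\Pi(1-x_i).
\]
We show that $y$ is a $\delta$-approximate equilibrium of $(A,b)$. Since $x_i\le2c_M$, we have
\[
\tfrac12\le1-2Dc_M-\textstyle\sum_hd_h\le\Pi_i\le1-d_1=\tfrac{63}{64}.
\]
By Lemma~\ref{lem:valid}, Lemma~\ref{lem:line} applies with $\kappa=\lambda^2$, and its error satisfies $|\theta|\le2n\lambda^2/s\le\lambda$.
So $|\E\,S_i-f_i(y)|\le\lambda Z$, where $f_i$ is viewed as an affine function on $\mathbb{R}^M$. With \eqref{eq:balance}, this gives
\begin{equation}
\label{eq:final}
\Bigl|\frac{z_i^D}{\Pi_i}-f_i(y)\Bigr|\le\lambda(1+Z)\qquad\text{for all } i\in[M].
\end{equation}

Suppose that $Z\ge1$. Then $|y_j|\le Z$ for all $j$, so $|f_i(y)|\le Z$ for all $i$. Applying \eqref{eq:final} to an index with $|z_i|=Z$ yields
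$Z\le Z^D\le\frac{63}{64}(1+2\lambda)Z<Z$, a contradiction. So $Z<1$, and $y\in[0,1]^M$. As $D$ is odd, $z_i^D$ has the sign of $z_i$, and so
\[
\reg\Bigl(\frac{z_i^D}{\Pi_i},\,y_i\Bigr)=\frac{|z_i|^D(1-|z_i|)}{2\Pi_i}\le\frac1D .
\]
By \eqref{eq:final}, $\reg(f_i(y),y_i)\le1/D+2\lambda\le2/D\le\delta$, as claimed.

Now take $\delta=\delta_0$, so that $D$ is a constant. The game has $n=3M+O(1)$ players, its payoffs are rational numbers computable in polynomial time, and it is
$2\gamma^{-2}$-bounded, with $\log(1/\gamma)=O(n^2)$. For $k>2$, add $k-2$ actions that belong to no menu, and let all payoffs be $0$ on histograms that use them.
By Lemma~\ref{lem:normalize} and Theorem~\ref{thm:polymatrix}, there is a constant $C$ for which finding a $2^{-Cn^2}$-approximate Nash equilibrium of a $k$-action
anonymous game is \PPAD-hard. Given $c>0$, apply Lemma~\ref{lem:pad} with some $n'=\poly(n)$ satisfying $3n'2^{-(n')^c}\le2^{-Cn^2}$. This proves hardness.
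Membership in \PPAD\ for a constant number of actions and accuracy $2^{-n^c}$ is proved in \cite{CDO15}.
\end{proof}

\end{document}
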